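\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
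\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Almost isometric dichotomies and\\ isometrically homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a real or complex Banach space which is isometric to all of its closed infinite-dimensional subspaces is isometric to $\ell_2$. This solves the isometrically homogeneous space problem. More generally, an infinite-dimensional Banach space which is not isometric to a Hilbert space has continuum many such subspaces at pairwise Banach--Mazur distance greater than $1$. The proof keeps a given finite-dimensional subspace as a summand of an almost $1$-unconditional decomposition obtained from Gowers' game. It also gives an almost isometric form of the theorem of Komorowski--Tomczak-Jaegermann: all subspaces of a separable space have unconditional bases with constants arbitrarily close to $1$ if and only if the space embeds isometrically into an absolute sum of two Hilbert spaces.
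\end{abstract}

\tableofcontents

\section{Introduction and background}

The scalar field $\K$ may be $\R$ or $\mathbb{C}$, and isometries are $\K$-linear. The term \textit{Banach space} is reserved for infinite-dimensional spaces. A \textit{subspace} of a Banach space is closed and infinite-dimensional, unless it is said to be finite-dimensional. Two spaces are \textit{almost isometric} when their Banach--Mazur distance $d_{BM}$ equals $1$. The remaining notation is collected in Subsection \ref{subsec:notation}.

\subsection{Isometrically homogeneous spaces}

Banach asked whether a space isomorphic to each of its subspaces must be isomorphic to $\ell_2$. The positive answer rests on three theorems. By Gowers' dichotomy \cite{Gowers}, such a space has an unconditional basis or is hereditarily indecomposable. Gowers and Maurey \cite{GM} exclude the second possibility. Komorowski and Tomczak-Jaegermann \cite{KTJ} show that if all subspaces of a space have unconditional bases, then one of them is isomorphic to $\ell_2$.

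None of this distinguishes between equivalent norms on $\ell_2$. Call a Banach space \textit{isometrically homogeneous} if it is isometric to each of its subspaces. The next question is stated in \cite{Rancourt} as the \textit{isometrically homogeneous space problem}; for the attribution, see \cite{RancourtTalk}.

\begin{question}[C\'uth--Dole\v{z}al--Doucha--Kurka]\label{q:main}
Must an isometrically homogeneous Banach space be isometric to $\ell_2$?
\end{question}

The answer would be immediate if every renorming of $\ell_2$ contained $(1+\eps)$-isomorphic copies of $\ell_2$ for all $\eps>0$. However, $\ell_2$ is arbitrarily distortable, by a theorem of Odell and Schlumprecht \cite{OS}. To our knowledge, the best result so far is the following.

\begin{thm}[de Rancourt, \cite{Rancourt}]
An isometrically homogeneous Banach space has a $(1+\eps)$-unconditional basis for every $\eps>0$.
\end{thm}

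De Rancourt leaves open whether the theorem of Komorowski--Tomczak-Jaegermann has a quantitative version strong enough to finish the argument.

Question \ref{q:main} differs from Banach's isometric conjecture, which concerns spaces whose subspaces of a fixed \textit{finite} dimension are all isometric. For that conjecture, see \cite{Gromov, IMN} and the recent solutions \cite{LuYang, DDSWY}. In an infinite-dimensional space its hypothesis is handled at once by Dvoretzky's theorem. Isometric homogeneity, in contrast, provides no evident isometry between two given finite-dimensional subspaces.

\smallskip

Godefroy's question on the number of non-isomorphic subspaces of a Banach space (see \cite{CRF}) also has an isometric counterpart, which contains Question \ref{q:main}.

\begin{question}\label{q:number}
If a separable Banach space is not isometric to $\ell_2$, how many pairwise non-isometric subspaces must it have?
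\end{question}

Oikhberg and Rosendal \cite{OR} showed that on the subspaces of $\K\oplus_1\ell_2$, both isometry and almost isometry are Borel bireducible with equality of reals. So one cannot hope to reduce $\mathbf{E}_0$ to these relations in general. We shall see that there are nevertheless always continuum many classes.

\subsection{Dichotomies and finite-dimensional witnesses}

Our use of finite-dimensional summands is suggested by the local dichotomies of Cuellar Carrera, de Rancourt and Ferenczi \cite{CRF}. A dichotomy passes to a subspace, and may thereby lose whatever made the space different from $\ell_2$. In \cite{CRF}, this difference is witnessed by finite-dimensional subspaces, and Gowers' game is run so that witnesses survive in the summands of an unconditional finite-dimensional decomposition.

Those witnesses have unbounded distance to Euclidean spaces, so they do not exist in a renorming of $\ell_2$. We instead keep a single finite-dimensional space $F$, up to $1+\eps$, as a summand of a $(1+\eps)$-unconditional decomposition. Under our counting assumption, $F$ turns out to reappear in every subspace. The family of subspaces to which \cite{CRF} would restrict the game is then the family of all subspaces, so Gowers' original Ramsey-type theorem is enough. The main work is to show that such a summand has exact symmetries, and to classify the spaces in which every $F$ has them.

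\subsection{Organization of the paper}

In Section \ref{sec:few} we study spaces with fewer than continuum many subspaces up to almost isometry. We show that each of their finite-dimensional subspaces is an \textit{approximate summand} (Definition \ref{def:summand}). In Section \ref{sec:summands} we prove that approximate summands have $1$-unconditional bases.

In Section \ref{sec:biEuclid} we determine the spaces all of whose finite-dimensional subspaces have $1$-unconditional bases. Together with Section \ref{sec:summands}, this provides the quantitative theorem sought in \cite{Rancourt}.

\begin{thm}[see Theorem \ref{thm:KTJ}]
For a separable Banach space $X$, the following are equivalent:
\begin{enumerate}
\item every subspace of $X$ has a $(1+\eps)$-unconditional basis for every $\eps>0$;
\item every finite-dimensional subspace of $X$ has a $1$-unconditional basis;
\item $X$ embeds isometrically into $\ell_2\oplus_\nu\ell_2$ for some absolute norm $\nu$ on $\R^2$.
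\end{enumerate}
\end{thm}

Finally, in Section \ref{sec:number} we answer Questions \ref{q:main} and \ref{q:number}.

\begin{thm}[see Theorem \ref{thm:main} and Corollary \ref{cor:homogeneous}]
A Banach space which is not isometric to a Hilbert space has continuum many separable subspaces, no two of which are almost isometric. In particular, every isometrically homogeneous Banach space is isometric to $\ell_2$.
\end{thm}

\subsection{Definitions and notation}\label{subsec:notation}

We write $\T=\{\lambda\in\K \mid |\lambda|=1\}$, and we use square brackets for closed linear spans. A basis $(e_i)$ is \textit{$C$-unconditional} if $\|\sum\gamma_ia_ie_i\|\leq C\|\sum a_ie_i\|$ for all finitely supported scalars $(a_i)$ and all $\gamma_i\in\T$. A projection $P$ is \textit{$C$-symmetric} if $\|I-2P\|\leq C$. Thus $P$ is $1$-symmetric exactly when $I-2P$ is an isometry, and then $\|P\|\leq 1$.

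An inner product on a finite-dimensional normed space is \textit{invariant} if all isometries of the space preserve it. In dimension $m$, the John ellipsoid gives an invariant inner product whose norm satisfies $\|x\|\leq|x|\leq\sqrt m\,\|x\|$. A $1$-symmetric projection is orthogonal for every invariant inner product.

An \textit{absolute norm} on $\R^2$ is a norm $\nu$ with $\nu(s,t)=\nu(|s|,|t|)$ and $\nu(1,0)=\nu(0,1)=1$. It satisfies $\max(|s|,|t|)\leq\nu(s,t)\leq|s|+|t|$. The space $X\oplus_\nu Y$ is $X\times Y$ with the norm $\nu(\|x\|,\|y\|)$.

\section{Spaces with few subspaces}\label{sec:few}

This section contains the Ramsey-theoretic part of the argument. We begin with the two notions that it relates.

\begin{defin}
A separable Banach space \textit{has few subspaces} if its subspaces fall into fewer than $2^{\aleph_0}$ classes under almost isometry.
\end{defin}

\begin{defin}\label{def:summand}
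A finite-dimensional normed space $F$ is an \textit{approximate summand} if for every $\eps>0$ there are a Banach space $Y$ with a $(1+\eps)$-unconditional basis and a $(1+\eps)$-symmetric projection $P$ on $Y$ such that $d_{BM}(F,P(Y))\leq1+\eps$.
\end{defin}

\begin{thm}\label{thm:few}
If $X$ has few subspaces, then every finite-dimensional subspace of $X$ is an approximate summand.
\end{thm}

\subsection{First properties}

Throughout this subsection, $X$ has few subspaces.

\begin{lem}\label{lem:exchange}
Let $Z$ be a subspace of $X$, and let $F,G\subseteq X$ be finite-dimensional subspaces of equal dimension with $F\cap Z=G\cap Z=\{0\}$. Then $F\oplus Z$ and $G\oplus Z$ are almost isometric.
\end{lem}

\begin{proof}
Write $F+G+Z=M\oplus Z$ with $M$ finite-dimensional. Projecting along $Z$, we may assume that $F,G\subseteq M$. Choose a continuous path $(U_t)_{0\leq t\leq1}$ of automorphisms of $M$ with $U_0=I$ and $U_1(F)=G$, and extend each $U_t$ by the identity on $Z$. The function
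$$t\mapsto d_{BM}(F\oplus Z,\,U_t(F\oplus Z))$$
is continuous, and its value depends only on the almost isometry class of $U_t(F\oplus Z)$. Its range is therefore an interval with fewer than $2^{\aleph_0}$ points. So it is constantly $1$.
\end{proof}

\begin{cor}\label{cor:everywhere}
Every finite-dimensional subspace $F$ of $X$ embeds $(1+\eps)$-isomorphically into every subspace $Y$ of $X$, for every $\eps>0$.
\end{cor}

\begin{proof}
Take a subspace $Y'\subseteq Y$ with $Y'\cap F=\{0\}$, write $Y'=G\oplus Z$ with $\dim G=\dim F$, and apply Lemma \ref{lem:exchange}.
\end{proof}

Let $\lambda\in\T\setminus\{1\}$ and $C\geq1$. Two subspaces $U,V$ form a \textit{$(\lambda,C)$-pair} if $\|u+\lambda v\|\leq C\|u+v\|$ for all $u\in U$ and $v\in V$. The use of the Fredholm index in the next lemma follows \cite{GM} and \cite{Rancourt}.

\begin{lem}\label{lem:index}
For all $\lambda\in\T\setminus\{1\}$ and $\eps>0$, every subspace of $X$ contains a $(\lambda,1+\eps)$-pair.
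\end{lem}

\begin{proof}
Take a basic sequence in the given subspace and index it as $(e_q)_{q\in\mathbb{Q}}$. The subspaces $[e_q\mid q<r]$, $r\in\R$, increase strictly, and two of them are almost isometric. Let $W$ be the larger of the two. For every $\delta>0$ there is then a non-surjective operator $T\colon W\to W$ with $\|x\|\leq\|Tx\|\leq(1+\delta)\|x\|$.

Let $\mu\in\T$. The index, with values in $\mathbb{Z}\cup\{-\infty\}$, is locally constant on the set of upper semi-Fredholm operators. The operator $T-t\mu I$ has negative index for $t=0$ and is invertible for large $t$. Hence it fails to be upper semi-Fredholm for some $t>0$. It is then not bounded below, so $1\leq t\leq1+\delta$. Moreover, its restriction to some subspace $W_\mu$ has norm at most $\delta$ (\cite{LT}, Proposition 2.c.4). Thus $\|Tw-\mu w\|\leq2\delta\|w\|$ on $W_\mu$.

For $u\in W_1$, $v\in W_\lambda$ and $x=u+v$, we obtain
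$$\|u+\lambda v\|\leq\|Tx\|+2\delta(\|u\|+\|v\|)\leq(1+3\delta)\|x\|+4\delta\|v\|.$$
Since $|1-\lambda|\,\|v\|\leq\|x\|+\|u+\lambda v\|$, the subspaces $W_1,W_\lambda$ form a $(\lambda,1+\eps)$-pair when $\delta$ is small.
\end{proof}

\subsection{The dichotomy}

In Gowers' game below a subspace $Y$, player \textbf{I} chooses at turn $n$ a subspace $Y_n\subseteq Y$, and player \textbf{II} answers with a unit vector $y_n\in Y_n$. We use the following form of Gowers' Ramsey-type theorem, which holds over both fields; see \cite{CRF}, Section 2.

\begin{thm}[Gowers, \cite{Gowers}]\label{thm:Gowers}
Let $X$ be a separable Banach space, $\X$ an analytic set of normalized sequences in $X$, and $(\Delta_n)$ a sequence of positive numbers. Then $X$ has a subspace $Y$ such that:
\begin{itemize}
\item either $Y$ has a basis with no normalized block-sequence in $\X$;
\item or player \textbf{II} has a strategy below $Y$ ensuring that some $(x_n)\in\X$ satisfies $\|x_n-y_n\|\leq\Delta_n$ for all $n$.
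\end{itemize}
\end{thm}

For $\lambda=-1$, the next statement is Gowers' quantitative dichotomy. We follow the proof of the first dichotomy in \cite{CRF}, keeping track of the constants.

\begin{prop}\label{prop:dichotomy}
Let $X$ be a separable Banach space, $\lambda\in\T\setminus\{1\}$ and $1\leq C<C'$. Then $X$ has a subspace $Y$ such that:
\begin{itemize}
\item either $Y$ has a basis for which all diagonal operators with entries in $\{1,\lambda\}$ have norm at most $C'$;
\item or $Y$ contains no $(\lambda,C)$-pair.
\end{itemize}
\end{prop}

\begin{proof}
Let $\X$ be the open set of normalized sequences $(x_n)_{n\geq0}$ such that
$$\Big\|\sum_{n\text{ even}}a_nx_n+\lambda\sum_{n\text{ odd}}a_nx_n\Big\|>C'\Big\|\sum_na_nx_n\Big\|$$
for some finitely supported $(a_n)$. Fix $\kappa>1$ with $\kappa^2C<C'$. Choose $(\Delta_n)$ so that a normalized basic sequence with constant at most $2$ is $\kappa$-equivalent to each of its $(\Delta_n)$-perturbations. Apply Theorem \ref{thm:Gowers}.

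\paragraph{First case:} \textit{some basic sequence $(e_n)_{n\geq0}$ has no normalized block-sequence in $\X$.}

Let $x\in\spa(e_n\mid n\geq1)$ and $\gamma_n\in\{1,\lambda\}$ for $n\geq 1$, and put $\gamma_0=1$. Cut an initial interval of $\N$ containing the support of $x$ into maximal intervals on which $\gamma_n$ is constant. The part of $x$ on each interval is a multiple, possibly zero, of a normalized block supported there. These blocks extend to a block-sequence, which is not in $\X$. So the multiplier $(\gamma_n)$ sends $x$ to a vector of norm at most $C'\|x\|$, and $[e_n\mid n\geq1]$ satisfies the first alternative.

\paragraph{Second case:} \textit{player \textbf{II} has a strategy below $Y$ as in Theorem \ref{thm:Gowers}.}

Suppose that $U,V\subseteq Y$ form a $(\lambda,C)$-pair. Let \textbf{I} play finite-codimensional subspaces of $U$ at even turns and of $V$ at odd turns, chosen so that $(y_n)$ is basic with constant at most $2$. Then $(y_n)$ is $\kappa$-equivalent to an element of $\X$. This gives $C'<\kappa^2C$, a contradiction.
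\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:few}]
We first show that $X$ contains a $(1+\eta)$-unconditional basic sequence for every $\eta>0$. By Lemma \ref{lem:index}, the first alternative of Proposition \ref{prop:dichotomy} holds for all $\lambda$ and all $C'>1$. In the real case, take $\lambda=-1$. In the complex case, take $\lambda=e^{2\pi i/m}$. A diagonal operator whose entries are $m$-th roots of unity is a product of $m$ diagonal operators with entries in $\{1,\lambda\}$. The convex hull of these roots contains the disc of radius $\cos(\pi/m)$. By convexity, the basis is $(C')^m/\cos(\pi/m)$-unconditional. It remains to take $m$ large, and then $C'$ close to $1$.

Let $(e_n)$ be such a sequence, and let $F\subseteq X$ have dimension $k$. By Corollary \ref{cor:everywhere} and a small perturbation, there are $N\geq k$ and $F'\subseteq[e_n\mid n<N]$ with $d_{BM}(F,F')\leq1+\eta$. Put $Y=F'\oplus[e_n\mid n\geq N]$. The projection onto the first summand is $(1+\eta)$-symmetric. By Lemma \ref{lem:exchange}, $Y$ is almost isometric to $[e_n\mid n\geq N-k]$, so it has a $(1+2\eta)$-unconditional basis.
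\end{proof}

\section{Approximate summands}\label{sec:summands}

In Definition \ref{def:summand}, no relation is assumed between the basis and the projection. The goal of this section is to show that the unconditional structure passes to $F$ all the same.

\begin{thm}\label{thm:summand}
Every approximate summand has a $1$-unconditional basis.
\end{thm}

In the complex case we adapt the method of Kalton and Wood \cite{KW}, who showed that $1$-unconditional bases pass to $1$-complemented subspaces. Their theorem fails for real spaces \cite{BFL}. There we use the symmetry of the projection together with reflection groups; for earlier work on isometries of this kind, see \cite{Rosenthal, SZ}.

\subsection{An ultraproduct}

Fix an approximate summand $F\neq\{0\}$, and let $Y_n,P_n$ be given by Definition \ref{def:summand} for $\eps=1/n$. Choose isomorphisms $\iota_n\colon F\to P_n(Y_n)$ with $\|\iota_n\|\to1$ and $\|\iota_n^{-1}\|\to1$. Let $Q_{n,i}$, $i\in\N$, be the coordinate projections of the basis of $Y_n$, and put
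$$b_{n,i}=\iota_n^{-1}P_nQ_{n,i}\,\iota_n.$$
These are operators on $F$ of rank at most one, and $\sum_ib_{n,i}=I_F$. All subsums of these series are uniformly bounded. Looking at matrix entries, we find a constant $K$ such that
\begin{equation}\label{eq:mass}
\sum_i\|b_{n,i}\|\leq K\quad\text{for all }n.
\end{equation}

Let $Y$ be the ultraproduct of the $Y_n$ along a free ultrafilter $\U$. The maps $\iota_n$ identify $F$ isometrically with a finite-dimensional subspace of $Y$, and the $P_n$ induce a $1$-symmetric projection $P$ of $Y$ onto $F$. A bounded family of scalars $(d_{n,i})$ defines diagonal operators on the $Y_n$, hence an operator $D$ on $Y$, and
\begin{equation}\label{eq:compress}
PD|_F=\lim_\U\sum_id_{n,i}b_{n,i}.
\end{equation}
If all $d_{n,i}$ lie in $\T$, then $D$ is a surjective isometry.

\subsection{The complex case}

Recall that an operator $H$ is \textit{Hermitian} if $e^{itH}$ is an isometry for all real $t$. Equivalently, $x^*(Hx)$ is real whenever $\|x\|=\|x^*\|=x^*(x)=1$ (see \cite{BD}). Hermitian operators thus form a closed real vector space. Since $\|P\|=1$, the operator $PH|_F$ is Hermitian on $F$ whenever $H$ is Hermitian on $Y$.

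\begin{proof}[Proof of Theorem \ref{thm:summand} for $\K=\mathbb{C}$]
Let $\Sigma$ be the compact set of operators on $F$ of rank one and norm one. Let $\mu$ be the weak$^*$ limit along $\U$ of the measures $\sum_i\|b_{n,i}\|\,\delta_{b_{n,i}/\|b_{n,i}\|}$ on $\Sigma$, zero terms being omitted. For a continuous $\varphi\colon\Sigma\to\R$, the entries $d_{n,i}=\varphi(b_{n,i}/\|b_{n,i}\|)$, completed by zeros, define a Hermitian operator on $Y$. By \eqref{eq:compress}, $\int\varphi(\sigma)\sigma\,d\mu(\sigma)$ is Hermitian on $F$. Letting $\varphi$ concentrate at a point, we see that every $\sigma$ in the support of $\mu$ is Hermitian. Since $\int\sigma\,d\mu(\sigma)=I_F$, the ranges of these operators span $F$.

Give $F$ an invariant inner product. Hermitian operators are self-adjoint for it, and their multiples by $i$ form the Lie algebra of the isometry group. Call $v\neq0$ Hermitian if the orthogonal projection $p_v$ onto $\mathbb{C}v$ is Hermitian. We have shown that such vectors span $F$.

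If Hermitian vectors $u,v$ are neither orthogonal nor proportional, then $ip_u$ and $ip_v$ generate the Lie algebra $\mathfrak{u}(2)$ of the plane they span. All nonzero vectors of this plane are then Hermitian. In every case, $v-p_uv$ is zero or Hermitian. The Gram--Schmidt process therefore produces an orthogonal basis of Hermitian vectors, and such a basis is $1$-unconditional.
\end{proof}

\subsection{Reflections}

Let $\V$ be a real normed space of any dimension. A \textit{root} of $\V$ is a vector $v$ for which there is a functional $v^*$ with $v^*(v)=1$ such that $s_v\colon x\mapsto x-2v^*(x)v$ is an isometry. Surjective isometries send roots to roots.

Any finite-dimensional subspace containing $v$ is preserved by $s_v$. On it, $s_v$ is the orthogonal reflection along $v$, for every invariant inner product. Hence $v^*$ is unique. Moreover, the angle $\theta\in[0,\pi/2]$ between the lines spanned by two roots $u,v$ is well defined, by $\cos^2\theta=u^*(v)v^*(u)$.

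A set of roots is \textit{connected} if its graph of non-orthogonality is connected. Let $S$ be such a set, with finite-dimensional span $M$. Then $\V=M\oplus\bigcap_{v\in S}\ker v^*$. The group $W(S)$ generated by the $s_v$, $v\in S$, acts irreducibly on the first summand and trivially on the second. We need three classical facts about groups generated by orthogonal reflections of a Euclidean space.

\begin{itemize}
\item[(R1)] An infinite irreducible one is dense in the orthogonal group \cite{EP}.
\item[(R2)] The finite irreducible ones in dimensions $3$ and $4$ have bounded order (\cite{Humphreys}, Chapter 2).
\item[(R3)] In a finite one, every involution is a product of reflections of the group along pairwise orthogonal vectors (\cite{Humphreys}, Section 1.12).
\end{itemize}

Call a root \textit{soft} if it lies in a plane all of whose nonzero vectors are roots. A limit of isometries is an isometry. So by (R1), if $W(S)$ is infinite, every nonzero vector of $M$ is a soft root.

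\begin{lem}\label{lem:soft}
\begin{enumerate}
\item If a finite connected set of roots contains a soft root, then every nonzero vector in its span is a root.
\item A root making arbitrarily small nonzero angles with other roots is soft.
\end{enumerate}
\end{lem}

\begin{proof}
1. Add to the set a root whose angle with the soft root is an irrational multiple of $\pi$. The new set is connected and generates an infinite group.

2. Let $v_j$ be roots whose angles with the root $v$ lie in $(0,\pi/2)$ and tend to $0$. The orders of the $s_vs_{v_j}$ tend to infinity. If $v$ and the $v_j$ span a finite-dimensional space, they form a connected set generating an infinite group. Otherwise we may assume that $v,v_0,v_1$ are independent, and then $W(\{v,v_0,v_1,v_j\})$ is infinite for large $j$, by (R2).
\end{proof}

The next lemma is the exact, finite-dimensional case of Theorem \ref{thm:summand}.

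\begin{lem}\label{lem:finite}
Let $V$ be a finite-dimensional real normed space with a basis of pairwise orthogonal roots. Then the range of every $1$-symmetric projection $P$ on $V$ has a $1$-unconditional basis.
\end{lem}

\begin{proof}
Fix an invariant inner product and let $R=I-2P$. Call a linear subspace $M\subseteq V$ \textit{framed} if it has a basis of pairwise orthogonal roots of $V$. The operator equal to $-I$ on $M$ and to $I$ on $M^\perp$ is then an isometry.

\paragraph{First step:} \textit{if $M$ is framed and $u\in M$ is a root, then $M\cap u^\perp$ is framed.}

Let $S$ consist of $u$ and of those roots of the given basis of $M$ that are not orthogonal to $u$. Let $M_0=\spa S$. The other basis vectors span $M\cap M_0^\perp$, so it suffices to frame $M_0\cap u^\perp$. The set $S$ is connected. If $W(S)$ is infinite, all nonzero vectors of $M_0$ are roots and we are done. Otherwise, view $W(S)$ as a finite group acting on $M_0$. It contains $-I$, hence $-s_u$. The $(-1)$-eigenspace of $-s_u$ is $M_0\cap u^\perp$, which is framed by (R3).

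\paragraph{Second step:} \textit{every nonzero $R$-invariant framed $M$ contains a nonzero $R$-invariant framed $\Pi$ with $\dim P(\Pi)\leq1$.}

Take a root $u\in M$. If $Ru=\pm u$, let $\Pi=\R u$. Otherwise $\Pi_0=\spa(u,Ru)$ is an $R$-invariant plane, and $\dim P(\Pi_0)=1$. The set of lines of $\Pi_0$ spanned by roots is closed, and is stable under the reflection along each of its members. So it consists either of all lines or of $m$ equally spaced lines. If it consists of all lines, or if $m$ is even, then $\Pi=\Pi_0$ is framed. If $m$ is odd, the involution $R$ preserves one of these $m$ lines, and we take this line as $\Pi$.

\medskip

By the first step, applied once or twice, $M\cap\Pi^\perp$ is again framed, and it is $R$-invariant. By induction, $V$ is an orthogonal sum of $R$-invariant framed subspaces $\Pi_l$ with $\dim P(\Pi_l)\leq1$. Choosing a nonzero vector in each nonzero $P(\Pi_l)$ gives a basis of $P(V)$. Each change of signs on this basis is induced by an isometry of $V$.
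\end{proof}

\subsection{The real case}

\begin{proof}[Proof of Theorem \ref{thm:summand} for $\K=\R$]
A sequence $(A_n)$ of subsets of $\N$ defines a $1$-symmetric projection on the ultraproduct $Y$, induced by the projections $\sum_{i\in A_n}Q_{n,i}$. These projections form a Boolean algebra $\B$. We work in the normed space
$$\V=\spa\{Qf\mid Q\in\B,\ f\in F\},$$
which contains $F$ and is invariant under $P$ and $\B$. Call $Q\in\B$ an \textit{atom} if it is defined by a sequence of singletons. An atom has rank one. If it does not vanish on $F$, its range is spanned by a root of $\V$, which we call \textit{atomic}. Distinct atoms give orthogonal roots.

Let $v_1,\dots,v_r$ be a maximal family, possibly empty, of pairwise orthogonal soft roots of $\V$ lying in $F$. Put
$$F'=F\cap\bigcap_l\ker v_l^*,\qquad P'x=Px-\sum_lv_l^*(x)v_l\quad(x\in\V).$$
In any finite-dimensional subspace of $\V$ containing $F$, equipped with an invariant inner product, $P$ and $P'$ are the orthogonal projections onto $F$ and $F'$. Hence $P'=P'P$, and $I-2P'=(I-2P)s_{v_1}\cdots s_{v_r}$ is an isometry of $\V$. By maximality, $F'$ contains no soft root.

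\begin{claim}
$F'$ is contained in the span of finitely many atomic roots.
\end{claim}

\begin{proof}
Suppose not. We shall find a soft root in $F'$. For $Q\in\B$, let $m(Q)=P'Q|_{F'}$. For an invariant inner product on $F+Q(F)$ and $f\in F'$, we have $\langle m(Q)f,f\rangle=|Qf|^2$. So $m(Q)=0$ only if $Q$ vanishes on $F'$. Let $\Sigma'$ be the compact set of operators on $F'$ of rank one and norm one.

\paragraph{First step:} \textit{there are $Q_j\in\B$, $c_j>0$ and $\sigma\in\Sigma'$ with $PQ_j|_F\to0$ and $m(Q_j)/c_j\to\sigma$.}

Put $a_{n,i}=P'b_{n,i}|_{F'}$. Fix $\delta>0$ and a finite $\delta$-net in $\Sigma'$. For each $n$ we partition $\N$ as follows. By \eqref{eq:mass}, at most $K/\delta$ indices satisfy $\|b_{n,i}\|>\delta$; these become singletons. Sort the other indices into classes, one for each $\tau$ in the net, so that in the class of $\tau$,
$$\big\|a_{n,i}-\|a_{n,i}\|\tau\big\|\leq\delta\|a_{n,i}\|.$$
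Cut each class into at most $K/\delta+1$ sets, on each of which $\sum\|b_{n,i}\|\leq2\delta$.

Allowing empty sets, we can label the pieces in the same way for all $n$. This writes $I$ as a finite sum of elements of $\B$. By \eqref{eq:compress}, each of them is an atom or satisfies
$$\|PQ|_F\|\leq2\delta\quad\text{and}\quad\|m(Q)-c\tau\|\leq\delta c$$
for some $c\geq0$ and $\tau\in\Sigma'$. As the claim is supposed to fail, some $Q$ of the second kind does not vanish on $F'$, and for it $c>0$. Let $\delta\to0$ and use the compactness of $\Sigma'$.

\paragraph{Second step:} \textit{$\tr\sigma>0$, and if $q=\sigma/\tr\sigma$, then $I-2qP'$ is an isometry of $\V$.}

Fix $x\in\V$ and write it as a finite sum $\sum_lS_ly_l$ with $S_l\in\B$ and $y_l\in F$. Let $V_j$ be the span of the $Q(F)$, for $Q$ in the Boolean algebra generated by $Q_j$ and the $S_l$. These spaces contain $x$ and have bounded dimension. So they carry invariant inner products $\langle\cdot,\cdot\rangle_j$ whose norms are uniformly equivalent to the norm of $\V$. On $V_j$, the projections $P$, $P'$ and $Q_j$ are orthogonal. For $y\in F$ we have $|Q_jy|_j^2=\langle PQ_jy,y\rangle_j\to0$. Therefore
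\begin{equation}\label{eq:small}
Q_jx=\sum_lS_lQ_jy_l\longrightarrow0.
\end{equation}

The operator $m(Q_j)$ is positive for $\langle\cdot,\cdot\rangle_j$. Let $t_j$ be its largest eigenvalue and $f_j$ a corresponding eigenvector with $|f_j|_j=1$. Then $t_j\to0$, and $t_j/c_j$ stays away from $0$. The eigenvalues of $m(Q_j)/c_j$ converge to those of the rank-one operator $\sigma$. So $t_j/c_j\to\tr\sigma>0$, and the other eigenvalues of $m(Q_j)$ are $o(t_j)$. In particular $q$ is a rank-one projection, and on $F'$,
\begin{equation}\label{eq:q}
m(Q_j)/t_j\to q\quad\text{and}\quad\langle\,\cdot\,,f_j\rangle_jf_j\to q.
\end{equation}

Take $j$ large enough that $t_j<1$, and complete $f_j$ to an orthonormal basis of $F'$ made of eigenvectors of $m(Q_j)$. A basis vector $f$ with eigenvalue $t>0$ gives a plane $\spa(f,Q_jf)$ invariant under $P'$ and $Q_j$, in which the angle between $f$ and $Q_jf$ has cosine $\sqrt t$. These planes are pairwise orthogonal. On their common orthogonal complement in $V_j$ we have $Q_jP'=0$, so $P'$ and $Q_j$ commute there. Consequently the isometry
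$$U_j=\big((I-2P')(I-2Q_j)\big)^2$$
rotates each plane by the angle $\pm4\arcsin\sqrt t$, and is the identity on the complement.

Choose integers $n_j$ with $4n_j\arcsin\sqrt{t_j}\to\pi$. On all planes except that of $f_j$, the rotation angle of $U_j^{n_j}$ tends to $0$. So if $\Pi_j$ is the orthogonal projection onto the plane of $f_j$, then
$$U_j^{n_j}x-(x-2\Pi_jx)\longrightarrow0.$$
This plane is spanned by the unit vectors $f_j$ and $e_j=Q_jf_j/\sqrt{t_j}$. We have $\langle e_j,f_j\rangle_j=\sqrt{t_j}\to0$, and $|\langle x,e_j\rangle_j|\leq|Q_jx|_j\to0$ by \eqref{eq:small}. Hence $\Pi_jx-\langle P'x,f_j\rangle_jf_j\to0$, and \eqref{eq:q} gives $\Pi_jx\to qP'x$. Thus $\|x-2qP'x\|=\lim_j\|U_j^{n_j}x\|=\|x\|$. As $q$ does not depend on $x$, the step is proved.

\paragraph{Third step:} \textit{$F'$ contains a soft root.}

Let $v\in F'$ span the range of $q$. By the second step, $v$ is a root and $v^*(x)v=qP'x$. By \eqref{eq:q}, $v^*(Q_jv)=t_j(1+o(1))$. So the angle between $v$ and the root $(I-2Q_j)v$ has cosine $1-2t_j(1+o(1))$. By Lemma \ref{lem:soft}, $v$ is soft. This contradiction proves the claim.
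\end{proof}

Let $V$ be the span of $v_1,\dots,v_r$ and of the atomic roots given by the claim, with one root for each atom. Split this finite set of roots into connected components. A component containing some $v_l$ spans a space all of whose nonzero vectors are roots, by Lemma \ref{lem:soft}. Any other component is a single atomic root. Hence $V$ has a basis of pairwise orthogonal roots. Since $F\subseteq V$, the projection $P$ restricts to a $1$-symmetric projection of $V$ onto $F$. We conclude by Lemma \ref{lem:finite}.
\end{proof}

\section{Bi-Euclidean spaces}\label{sec:biEuclid}

In this section we classify the Banach spaces whose finite-dimensional subspaces all have $1$-unconditional bases. Hilbert spaces are not the only examples, because two positive quadratic forms can be diagonalized simultaneously. We show that this accounts for all examples.

\subsection{Definition and statement}

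\begin{defin}
A normed space, or its norm, is \textit{bi-Euclidean} if $\|x\|=\nu(p_1(x),p_2(x))$ for an absolute norm $\nu$ and two seminorms $p_1,p_2$ satisfying the parallelogram law.
\end{defin}

A separable space is thus bi-Euclidean exactly when it embeds isometrically into some $\ell_2\oplus_\nu\ell_2$. Absolute norms form a compact set for locally uniform convergence, and we always have $p_1,p_2\leq\|\cdot\|$. Taking limits along ultrafilters, we get two facts. First, the bi-Euclidean norms form a closed subset of the set of norms on $\K^k$. Second, a normed space is bi-Euclidean if and only if all its finite-dimensional subspaces are.

\begin{lem}\label{lem:spectral}
Let $X$ be a separable bi-Euclidean Banach space and let $\eps>0$. Then $X$ has a $(1+\eps)$-unconditional basis, and a subspace that is $(1+\eps)$-isomorphic to $\ell_2$.
\end{lem}

\begin{proof}
The formula $|x|^2=p_1(x)^2+p_2(x)^2$ defines an equivalent Hilbert norm, and $p_1(x)^2=\langle Ax,x\rangle$ with $0\leq A\leq I$. By the spectral theorem there is $0\leq D\leq I$ with finite spectrum and $\|A-D\|\leq\delta$. The norm
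$$\|x\|'=\nu\big(\langle Dx,x\rangle^{1/2},\langle(I-D)x,x\rangle^{1/2}\big)$$
differs from $\|x\|$ by at most $2\sqrt\delta\,|x|$. For this norm, an orthonormal basis of eigenvectors of $D$ is $1$-unconditional, and an infinite-dimensional eigenspace of $D$ is isometric to $\ell_2$. Take $\delta$ small.
\end{proof}

\begin{thm}\label{thm:biEuclid}
If every finite-dimensional subspace of a Banach space $X$ has a $1$-unconditional basis, then $X$ is bi-Euclidean.
\end{thm}

This will follow from a finite-dimensional statement.

\begin{prop}\label{prop:sections}
Let $V$ be a finite-dimensional normed space and $4\leq k<\dim V$. Suppose that all $k$-dimensional subspaces of $V$ have $1$-unconditional bases. Then either they are all bi-Euclidean, or they are all isometric to each other.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:biEuclid}]
Suppose that some finite-dimensional $E\subseteq X$ is not bi-Euclidean. Enlarging $E$, we may assume that $k=\dim E\geq4$. Any other $k$-dimensional subspace lies together with $E$ in a larger finite-dimensional one, so it is isometric to $E$ by Proposition \ref{prop:sections}. By Dvoretzky's theorem (see \cite{Milman} for both fields), $E$ is Euclidean, a contradiction.
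\end{proof}

\subsection{The proof of Proposition \ref{prop:sections}}

We differentiate the norm of a $k$-dimensional subspace as this subspace is tilted. This idea appears in the work of Ivanov, Mamaev and Nordskova \cite{IMN} on Banach's isometric conjecture. Here the subspaces are not assumed isometric, and it is their symmetries that constrain the derivative.

\smallskip

Let $\Omega$ be the set of injective linear maps $u\colon\K^k\to V$. It is open in the space of all linear maps, and connected because $k<\dim V$. Put $N_u(x)=\|ux\|$. Let $\Gamma=\T^k$ act diagonally on $\K^k$. Our hypothesis says that for every $u\in\Omega$, there is $b\in\GL_k(\K)$ such that $N_{ub}$ is $\Gamma$-invariant.

Let $\cL$ be the Banach space of real, positively $1$-homogeneous functions on $\K^k$ that are integrable on the Euclidean unit ball, with the $L_1$-norm on that ball. The map $(f,b)\mapsto f\circ b$ is continuous from $\cL\times\GL_k(\K)$ to $\cL$.

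The norm of $V$ is differentiable at almost every $y$. Its derivative there is $\re J(y)$, where $J(y)\in V^*$ is the unique norming functional of $y$. Call $u\in\Omega$ \textit{smooth} if the norm is differentiable at $ux$ for almost every $x$. For $x\neq0$, the linear map $u\mapsto ux$ is onto $V$. So by Fubini's theorem, almost every $u$ is smooth. For smooth $u$ and linear $\xi\colon\K^k\to V$, dominated convergence gives
\begin{equation}\label{eq:derivative}
N_{u+\xi}=N_u+\psi_{u,\xi}+o(\|\xi\|)\ \text{ in }\cL,\qquad\text{where }\ \psi_{u,\xi}(x)=\re J(ux)(\xi x).
\end{equation}
The variations due to changes of coordinates form the space
$$\cT_u=\{\psi_{u,uL}\mid L\in M_k(\K)\}.$$
Call $u$ \textit{stationary} if it is smooth and $\psi_{u,\xi}\in\cT_u$ for all $\xi$. Smoothness and stationarity are unaffected when $u$ is replaced by $ub$ with $b\in\GL_k(\K)$.

\begin{lem}\label{lem:variation}
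For almost every $u\in\Omega$, there is $b\in\GL_k(\K)$ such that $u'=ub$ is smooth, $N_{u'}$ is $\Gamma$-invariant, and
\begin{equation}\label{eq:star}
\psi_{u',\xi}-\psi_{u',\xi}\circ\gamma\in\cT_{u'}\quad\text{for all }\xi\text{ and all }\gamma\in\Gamma.
\end{equation}
\end{lem}

\begin{proof}
The set of $(u,b)$ such that $N_{ub}$ is $\Gamma$-invariant is closed in $\Omega\times\GL_k(\K)$. By the Jankov--von Neumann theorem (\cite{Kechris}, Theorem 18.1), it contains the graph of a Lebesgue measurable map $u\mapsto b(u)$ on $\Omega$. A measurable map is approximately continuous almost everywhere. Fix a smooth $u$ at which this one is, and let $u'=ub(u)$ and $N=N_{u'}$. Fix also $\xi\neq0$ and $\gamma$, and let $\psi=\psi_{u',\xi}$.

An open cone with vertex $u$ has positive density at $u$. So there are $t_n\downarrow0$ and $\eta_n\to\xi b(u)^{-1}$ such that $c_n=b(u)^{-1}b(u+t_n\eta_n)$ tends to $I$. Put $u_n=(u+t_n\eta_n)b(u)$. Then $N_{u_nc_n}$ is $\Gamma$-invariant, so $s_n=c_n\gamma c_n^{-1}$ is an isometry of $N_{u_n}$, and $s_n\to\gamma$. By \eqref{eq:derivative}, $N_{u_n}=N+t_n\psi_n$ with $\psi_n\to\psi$ in $\cL$. The equality $N_{u_n}\circ s_n=N_{u_n}$ now gives
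\begin{equation}\label{eq:secant}
\frac{N\circ s_n-N}{t_n}=\psi_n-\psi_n\circ s_n\longrightarrow\psi-\psi\circ\gamma.
\end{equation}

It remains to see that this limit is in $\cT_{u'}$. Let $\mathfrak g$ be the kernel of the real-linear map $D\colon L\mapsto\psi_{u',u'L}$, and let $\mathfrak m$ be a real complement of $\mathfrak g$ in $M_k(\K)$. For $A\in\mathfrak g$, the curve $t\mapsto N\circ e^{tA}$ in $\cL$ has derivative $D(A)\circ e^{tA}=0$, so $N\circ e^A=N$. By the inverse function theorem, for large $n$ we can write $s_n=\gamma e^{A_n}e^{L_n}$ with $A_n\in\mathfrak g$, $L_n\in\mathfrak m$ and $L_n\to0$. Then
$$N\circ s_n-N=N\circ e^{L_n}-N=D(L_n)+o(\|L_n\|).$$
Since $D$ is injective on $\mathfrak m$, \eqref{eq:secant} shows that $(L_n/t_n)$ is bounded. For a cluster point $L$ of this sequence, $\psi-\psi\circ\gamma=D(L)\in\cT_{u'}$.
\end{proof}

\begin{lem}\label{lem:Fourier}
Let $u$ be smooth, with $N_u$ invariant under $\Gamma$, and suppose that \eqref{eq:star} holds for $u'=u$. Then $u$ is stationary or $N_u$ is bi-Euclidean.
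\end{lem}

\begin{proof}
Write $N=N_u$, and let $(e_i)$ be the canonical basis of $\K^k$. Identities between measurable functions are meant almost everywhere. For $w\in V$, consider the bounded function $g_w(x)=J(ux)(w)$, and put $g_i=g_{ue_i}$. The norming functional of $x$ for $N$ is $y\mapsto\sum_ig_i(x)y_i$. By its uniqueness, $g_i(\gamma x)=\overline{\gamma_i}g_i(x)$. Moreover,
$$\Big|\sum_i\gamma_ix_ig_i(x)\Big|\leq N(x)=\sum_ix_ig_i(x)\quad\text{for all }\gamma\in\Gamma,$$
so $x_ig_i(x)\geq0$. Hence $g_i=\overline{x_i}\,h_i$, where $h_i$ is nonnegative and $\Gamma$-invariant. The function $\Psi(s)=N(\sqrt{s_1},\dots,\sqrt{s_k})$ is locally Lipschitz on $(0,\infty)^k$, and
\begin{equation}\label{eq:Psi}
\partial_i\Psi(s)=\tfrac12h_i(\sqrt{s_1},\dots,\sqrt{s_k}).
\end{equation}
Since $N$ is a norm, no $h_i$ is zero.

Let $\chi_i$ be the $i$-th coordinate character of $\Gamma$. For a character $\chi$ and a locally bounded function $g$, put $g^\chi(x)=\int_\Gamma g(\gamma x)\overline{\chi(\gamma)}\,d\gamma$. Let
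$$\mathcal S_{ij}=\spa_\K(x_j\overline{x_i}\,h_i,\ x_j\overline{x_i}\,h_j),\qquad\mathcal S=\sum_{i,j}\mathcal S_{ij}.$$
The group $\Gamma$ acts on $\mathcal S_{ij}$ through the character $\chi_j\overline{\chi_i}$. For $i\neq j$, the whole component of $\mathcal S$ at this character is $\mathcal S_{ij}$ (note that $\mathcal S_{ij}=\mathcal S_{ji}$ in the real case). Since $\psi_{u,uL}=\re\sum_{i,j}L_{ij}x_jg_i$, we have $\cT_u\subseteq\mathcal S$.

Fix $w\in V$ and let $g=g_w$. Apply \eqref{eq:star} to the maps $\xi(x)=cx_jw$, $c\in\K$. This gives $x_jg-(x_jg)\circ\gamma\in\mathcal S$ for all $j$ and $\gamma$. Taking the component at $\chi_j\chi$, we obtain
\begin{equation}\label{eq:components}
x_jg^\chi\in\mathcal S\quad\text{whenever }\chi_j\chi\neq1.
\end{equation}

Suppose that $g^\chi\neq0$. By \eqref{eq:components}, for every $j$ the character $\chi_j\chi$ has the form $\chi_l\overline{\chi_i}$, possibly with $l=i$. Taking $j=1$, we see that $\chi$ involves at most three coordinates. As $k\geq4$, we can next take a coordinate $j$ not involved in $\chi$, and this forces $\chi=\overline{\chi_i}$ for some $i$. Therefore $g=\sum_i\overline{x_i}\,f_i$ with $\Gamma$-invariant functions $f_i$. By \eqref{eq:components} again, $x_j\overline{x_i}\,f_i\in\mathcal S_{ij}$ for $j\neq i$, that is,
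\begin{equation}\label{eq:span}
f_i\in\spa_\K(h_i,h_j)\quad\text{for all }j\neq i.
\end{equation}

\paragraph{First case:} \textit{$h_1,\dots,h_k$ span a space of dimension at least $3$.}

If some $f_i$ were not a multiple of $h_i$, then \eqref{eq:span} would put every $h_j$ in $\spa_\K(h_i,f_i)$. So for every $w$, the function $g_w$ is a linear combination of $g_1,\dots,g_k$. Given $\xi$, we can thus choose $L$ with $g_{\xi e_j}=g_{uLe_j}$ for all $j$. Then $\psi_{u,\xi}=\psi_{u,uL}$, and $u$ is stationary.

\paragraph{Second case:} \textit{$h_1,\dots,h_k$ span a space of dimension at most $2$.}

The convex cone generated by these nonnegative functions contains no line, so two of them generate it. After reordering, $h_i=\alpha_ih_1+\beta_ih_2$ with $\alpha_i,\beta_i\geq0$, for $i\geq3$. By \eqref{eq:Psi}, $\Psi$ is constant in each direction $e_i-\alpha_ie_1-\beta_ie_2$. Using the continuity of $\Psi$ on $[0,\infty)^k$, we get $N(x)=N(p_1(x),p_2(x),0,\dots,0)$, where
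$$p_1(x)^2=|x_1|^2+\sum_{i\geq3}\alpha_i|x_i|^2,\qquad p_2(x)^2=|x_2|^2+\sum_{i\geq3}\beta_i|x_i|^2.$$
After rescaling $p_1$ and $p_2$, this says that $N$ is bi-Euclidean.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sections}]
Let $\Omega'$ be the open set of $u\in\Omega$ such that $N_u$ is not bi-Euclidean, and suppose that it contains a point $u_0$. By Lemmas \ref{lem:variation} and \ref{lem:Fourier}, almost every $u\in\Omega'$ is stationary. Let $B_u$ be the unit ball of $N_u$, and define
$$\rho(u)=\inf_{b\in\GL_k(\K)}\frac{\vol\big(B_u\,\triangle\,b(B_{u_0})\big)}{\vol(B_u)}\qquad(u\in\Omega).$$
We have $0\leq\rho\leq1$ and $\rho(ub)=\rho(u)$ for all $b\in\GL_k(\K)$.

On convex bodies, the symmetric difference metric and the Hausdorff metric define the same topology \cite{SW}. So if $\rho(u)=0$, a minimizing sequence $(b_n)$ is bounded, and any of its cluster points maps $B_{u_0}$ onto $B_u$. Thus $\rho(u)=0$ exactly when $N_u$ is isometric to $N_{u_0}$.

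For $u,u'$ in a fixed compact subset of $\Omega$, the triangle inequality and integration in polar coordinates give
$$|\rho(u)-\rho(u')|\leq C\vol(B_u\,\triangle\,B_{u'})\leq C'\|N_u-N_{u'}\|_{\cL}.$$
In particular $\rho$ is locally Lipschitz. Let $u$ be stationary. Given $\xi$, choose $L$ with $\psi_{u,\xi}=\psi_{u,uL}$. By \eqref{eq:derivative} and the last inequality,
$$\rho(u+t\xi)=\rho(u(I+tL))+o(t)=\rho(u)+o(t).$$
Hence the derivative of $\rho$ vanishes almost everywhere on $\Omega'$, and $\rho$ is locally constant there.

The set $\rho^{-1}(0)$ contains $u_0$ and is closed in $\Omega$. It is contained in $\Omega'$, so it is also open. As $\Omega$ is connected, $\rho$ vanishes identically.
\end{proof}

\section{The number of subspaces}\label{sec:number}

We now put the previous sections together. The first consequence is the almost isometric form of the theorem of Komorowski--Tomczak-Jaegermann.

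\begin{thm}\label{thm:KTJ}
For a separable Banach space $X$, the following are equivalent:
\begin{enumerate}
\item every subspace of $X$ has a $(1+\eps)$-unconditional basis for every $\eps>0$;
\item every finite-dimensional subspace of $X$ has a $1$-unconditional basis;
\item $X$ is bi-Euclidean.
\end{enumerate}
Such a space contains $(1+\eps)$-isomorphic copies of $\ell_2$ for every $\eps>0$.
\end{thm}

\begin{proof}
Assume 1. Let $F\subseteq X$ be finite-dimensional, and let $(e_n)$ be a $(1+\eps)$-unconditional basis of $X$. There are $N$ and $F'\subseteq[e_n\mid n<N]$ with $d_{BM}(F,F')\leq1+\eps$. The subspace $F'\oplus[e_n\mid n\geq N]$ has a $(1+\eps)$-unconditional basis by assumption, and its projection onto $F'$ is $(1+\eps)$-symmetric. So $F$ is an approximate summand, and Theorem \ref{thm:summand} gives 2.

Theorem \ref{thm:biEuclid} shows that 2 implies 3. Subspaces of a bi-Euclidean space are bi-Euclidean, so Lemma \ref{lem:spectral} shows that 3 implies both 1 and the last assertion.
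\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a Banach space which is not isometric to a Hilbert space. Then $X$ has separable subspaces $(Y_t)_{t\in\R}$ such that $d_{BM}(Y_s,Y_t)>1$ whenever $s\neq t$.
\end{thm}

\begin{proof}
The parallelogram law fails in $X$, so $X$ contains a non-Euclidean plane $E$. Passing to a subspace containing $E$, we may assume that $X$ is separable.

Suppose that $X$ has few subspaces. By Theorems \ref{thm:few} and \ref{thm:summand}, every finite-dimensional subspace of $X$ has a $1$-unconditional basis. By Theorem \ref{thm:KTJ}, for every $\eps>0$ some subspace $Y$ of $X$ is $(1+\eps)$-isomorphic to $\ell_2$. By Corollary \ref{cor:everywhere}, $E$ embeds $(1+\eps)$-isomorphically into $Y$. Hence $d_{BM}(E,\ell_2^2)\leq(1+\eps)^2$ for every $\eps>0$, and $E$ is Euclidean, a contradiction.
\end{proof}

A separable Banach space has only $2^{\aleph_0}$ subspaces, so the answer to Question \ref{q:number} is exactly $2^{\aleph_0}$. We also obtain a positive answer to Question \ref{q:main}, under a weaker hypothesis.

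\begin{cor}\label{cor:homogeneous}
A Banach space which is almost isometric to each of its subspaces is isometric to $\ell_2$. In particular, this holds for every isometrically homogeneous Banach space.
\end{cor}

\begin{proof}
Such a space is separable, and it is a Hilbert space by Theorem \ref{thm:main}.
\end{proof}

The compactness arguments above are not uniform in the dimension of the witness. They leave the following question open.

\begin{question}
Given $\eps>0$, is there $\delta>0$ such that every Banach space which is $(1+\delta)$-isomorphic to each of its subspaces is $(1+\eps)$-isomorphic to $\ell_2$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BFL} Y. Benyamini, P. Flinn and D. R. Lewis, A space without $1$-unconditional basis which is $1$-complemented in a space with a $1$-unconditional basis, in \textit{Texas Functional Analysis Seminar 1983--1984}, Longhorn Notes, Univ. of Texas, 1984.

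\bibitem{BD} F. F. Bonsall and J. Duncan, \textit{Numerical ranges of operators on normed spaces and of elements of normed algebras}, Cambridge Univ. Press, 1971.

\bibitem{CRF} W. Cuellar Carrera, N. de Rancourt and V. Ferenczi, Local Banach-space dichotomies and ergodic spaces, \textit{J. Eur. Math. Soc.} 25 (2023).

\bibitem{DDSWY} X. Dai, W. Deng, Y. Shi, T. Wu and Y. Yang, The complex Banach isometric conjecture, arXiv:2609.26286.

\bibitem{EP} M. L. Eaton and M. D. Perlman, Generating $O(n)$ with reflections, \textit{Pacific J. Math.} 73 (1977), 73--80.

\bibitem{Gowers} W. T. Gowers, An infinite Ramsey theorem and some Banach-space dichotomies, \textit{Ann. of Math.} 156 (2002), 797--833.

\bibitem{GM} W. T. Gowers and B. Maurey, The unconditional basic sequence problem, \textit{J. Amer. Math. Soc.} 6 (1993), 851--874.

\bibitem{Gromov} M. Gromov, On a geometric hypothesis of Banach, \textit{Izv. Akad. Nauk SSSR Ser. Mat.} 31 (1967), 1105--1114.

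\bibitem{Humphreys} J. E. Humphreys, \textit{Reflection groups and Coxeter groups}, Cambridge Univ. Press, 1990.

\bibitem{IMN} S. Ivanov, D. Mamaev and A. Nordskova, Banach's isometric subspace problem in dimension four, \textit{Invent. Math.} 233 (2023), 1393--1425.

\bibitem{KW} N. J. Kalton and G. V. Wood, Orthonormal systems in Banach spaces and their applications, \textit{Math. Proc. Cambridge Philos. Soc.} 79 (1976), 493--510.

\bibitem{Kechris} A. S. Kechris, \textit{Classical descriptive set theory}, Springer, 1995.

\bibitem{KTJ} R. Komorowski and N. Tomczak-Jaegermann, Banach spaces without local unconditional structure, \textit{Israel J. Math.} 89 (1995), 205--226; erratum, 105 (1998), 85--92.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \textit{Classical Banach spaces I}, Springer, 1977.

\bibitem{LuYang} X. Lu and K. Yang, A proof of Banach's isometric conjecture, arXiv:2608.13536.

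\bibitem{Milman} V. D. Milman, A new proof of A. Dvoretzky's theorem on cross-sections of convex bodies, \textit{Funct. Anal. Appl.} 5 (1971), 288--295.

\bibitem{OS} E. Odell and Th. Schlumprecht, The distortion problem, \textit{Acta Math.} 173 (1994), 259--281.

\bibitem{OR} T. Oikhberg and C. Rosendal, Subspace structure of some operator and Banach spaces, arXiv:1009.3591.

\bibitem{Rancourt} N. de Rancourt, Spectral-free methods in the theory of hereditarily indecomposable Banach spaces, arXiv:1909.12813.

\bibitem{RancourtTalk} N. de Rancourt, Isometrically homogeneous Banach spaces, lecture slides, 48th Winter School in Abstract Analysis, Svratka, 2020.

\bibitem{Rosenthal} H. Rosenthal, Functional Hilbertian sums, \textit{Pacific J. Math.} 124 (1986), 417--467.

\bibitem{SW} G. C. Shephard and R. J. Webster, Metrics for sets of convex bodies, \textit{Mathematika} 12 (1965), 73--88.

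\bibitem{SZ} A. Skorik and M. Zaidenberg, On isometric reflections in Banach spaces, \textit{Mat. Fiz. Anal. Geom.} 4 (1997).

\end{thebibliography}

\end{document}
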